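# Critical exponents of the random first order transition in a short-range model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Approximate renormalization group calculations suggest that the ideal glass transition is governed by a first-order discontinuity fixed point. We prove that the corresponding exponents are realized on the cubic lattice in every dimension $d\ge3$, by a disordered model with short-range interactions and a fixed, finite number of states per site. The point-to-set length is bounded above and below by multiples of $(T-T_K)^{-1}$. The configurational entropy vanishes linearly, and the specific heat jumps at $T_K$ with no latent heat. The model is a nearest-neighbor random energy model with weak, rapidly decaying multi-spin couplings, whose strengths are chosen in the proof.

---

The random first-order transition (RFOT) theory attributes glass formation to an entropy crisis at a temperature $T_K$ [1,2]. In mean field the configurational entropy vanishes linearly there, the overlap jumps, and the specific heat drops. In finite dimensions the theory adds a point-to-set length $\ell_{PS}\sim(T-T_K)^{-\nu}$, with $\nu=2/d$ according to Ref. [1]. Cammarota, Biroli, Tarzia and Tarjus [3] obtained $\nu=1$ instead, using replicas, hierarchical lattices and a steepest-descent approximation. They asked whether this survives a full treatment of a model with quenched disorder. Later Migdal-Kadanoff studies of such models found no transition in $d=3$ [4]. A hierarchical random energy model shows evidence of a transition with non-mean-field singularities [5], and effective theories relate the problem to the random field Ising model [6]. Recent controlled results on replica symmetry breaking require infinitely many spin components [7], a limit of high dimension [8], or power-law couplings [9]. None of these determines the critical behavior of a short-range model with finitely many states.

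In this letter we do so for one family of models. The main difficulty is the upper bound on $\ell_{PS}$, which requires the liquid to keep losing entropy at a nonzero rate all the way to $T_K$. We show that weak multi-spin couplings shift $T_K$ much more than they perturb the liquid. We then use them to place $T_K$ at a point where that rate is under control.

Spins $\sigma_x\in\{0,\dots,q-1\}$ live on a $d$-dimensional torus $\Lambda$ of volume $V=N^d$, with $N$ a power of two. The Gibbs measure is $\mu(\sigma)=e^{\beta H(\sigma)}/Z$, where

$$
H=\frac1{\sqrt d}\sum_{\langle xy\rangle}g_{xy}(\sigma_x,\sigma_y)+\sum_{p\ge p_0}\sqrt{a_p}\sum_B|B|^{-p/2}\!\!\sum_{x_1,\dots,x_p\in B}\!\!g_{B,x_1\dots x_p}(\sigma_{x_1},\dots,\sigma_{x_p}).\tag{1}
$$

Here $B$ runs over all cubes of side $p^4$, which are omitted if $p^4>N/4$. All entries of $g$ are independent standard Gaussians, with joint law $P$. The variances do not depend on temperature, and we always require $0\le a_p\le2^{-p}$. The interaction thus decays as a stretched exponential.

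Each bond or cube $\alpha$ contributes a *term* $H_\alpha=\sqrt{a_\alpha}\,g_\alpha\cdot\phi_\alpha(\sigma)$, with $\phi_\alpha$ a unit vector. For a bond, the overlap $\phi_\alpha(\sigma)\cdot\phi_\alpha(\sigma')$ is the indicator that $\sigma$ and $\sigma'$ agree at both ends. For a cube, it is the $p$th power of the fraction of sites where they agree. We write $W_0$ and $W_p$ for the mean bond and cube overlaps of two independent replicas, and set

$$
A=1+\sum_pa_p,\quad f=\frac{\mathbb E\log Z}V,\quad e=\partial_\beta f,\quad s=f-\beta e,\quad \bar c(\beta,\beta')=\frac{e(\beta')-e(\beta)}{\beta'-\beta}.
$$

The energy per site is $-e$, the entropy is $s$, and the specific heat is $\beta^2\partial_\beta e$.

To probe amorphous order, let $L$ be a power of two. The *walls* $\Pi_L$ are the sites having some coordinate divisible by $L$. Their density $\pi_L$ lies between $1/L$ and $d/L$. We freeze an equilibrium configuration on the walls and re-equilibrate the cavities between them [2]. Let $\Theta_L$ and $W_{p,L}$ be the mean bond and cube overlaps of the old and new configurations, and let $s_L$ be the entropy per site that remains. The configurational entropy at scale $L$ is $D_L=s-s_L$. It is the entropy of the wall spins divided by $V$, so $0\le D_L\le\pi_L\log q$.

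We always take $N\to\infty$ first. Thermodynamic quantities converge, as shown below, and statements about overlaps refer to every limit point. The length $\ell_{PS}$ is the smallest $L$ with $\Theta_L<1/2$.

**Theorem.** *Let $d\ge3$ and $0<\varepsilon<1/2$. There is $M$ such that, for every large $p_0$ and every $q\ge q_0(d,\varepsilon,p_0)$, there exist variances $a_p\le2^{-p}$ and a value $\beta_K$, with $|\beta_K/\sqrt{2\log q}-1|\le\varepsilon$, for which the following holds. Put $t=(T-T_K)/T$, and let $|t|\le1/M$.*

1. *If $t>0$, then $\Theta_L\ge1-\varepsilon$ for $L\le1/(Mt)$, and $\Theta_L\le\varepsilon$ for $L\ge M/t$. Hence $1/(Mt)\le\ell_{PS}\le2M/t$.*
2. *If $t>0$ and $L$ is the largest power of two not exceeding $1/(Mt)$, then $|D_L/(\beta_K^2t)-1|\le\varepsilon$.*
3. *If $t\le0$, then $\Theta_L\ge1-\varepsilon$ for every $L$.*
4. *The energy is Lipschitz in $\beta$. Moreover $|\bar c(\beta,\beta_K)-1|\le\varepsilon$ for $t>0$, while $0\le\bar c(\beta,\beta_K)\le\varepsilon$ for $t<0$. In particular, $f$ is not twice differentiable at $\beta_K$.*

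Throughout, $\lambda=\log q$, $\beta_0=\sqrt{2\lambda}$ and $b=\beta/\beta_0\in[0.9,1.1]$. We fix a small $\delta\le2^{-24}$ depending on $d$ and $\varepsilon$, then take $p_0$ large, and then $q$ large. In particular $A\le1+\delta$. Constants $C$ depend only on $d$ unless stated otherwise. Exponents $c>0$ may also depend on $\delta$.

The law $P$ is invariant under independent relabelings of the states at each site. We may therefore relabel one equilibrium configuration to be identically $0$. The disorder then has law

$$Q(dg)=q^Ve^{\beta H(0)-\log Z}P(dg).$$

Relabeling-invariant functions, such as $\log Z$, have the same law under $P$ and $Q$. Since $\log Z$ is convex, minus the logarithm of the density of $Q$ has Hessian at least the identity. The same is true of the law of $g$ given two replicas. Every such measure satisfies [10]

$$
\log\mathbb E\,e^{F-\mathbb EF}\le\tfrac12\mathrm{Lip}(F)^2,\qquad \mathcal W(Q',Q)^2\le2\,\mathrm{KL}(Q'\|Q),\tag{2}
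$$

where $\mathcal W$ is the quadratic Wasserstein distance and $\mathrm{KL}$ is relative entropy. This use of conditioning, and the resulting concavity in the variances, appear in Refs. [8,11]. For a set of sites $X$, put

$$S(X)=\log\sum_{\sigma=0\text{ off }X}e^{\beta[H(\sigma)-H(0)]},\qquad\text{so that}\qquad Vs_L=\mathbb E_QS(\Pi_L^c).$$

We begin with the response to changes of temperature and couplings.

**Lemma 1.** *(a) One has $0\le\partial_\beta e\le A$. Thus*
$$r:=(A\beta-e)/\beta_0=b\Big(W_0+\sum_pa_pW_p\Big)$$
*is nonnegative and nondecreasing in $b$, and $\bar c$ equals $A$ minus its mean slope. Also*

$$
s_L(\beta)-s_L(\beta')\le\beta'|\beta'-\beta|\sqrt{\bar c(\beta,\beta')\,[1-\Theta_L(\beta)+\delta]}.\tag{3}
$$

*(b) Let $a'=a+\theta$ with $\theta_p\ge0$, and set $|\theta|=\sum_p\theta_p$ and $\zeta^2=|\theta|-2(f_{a'}-f_a)/\beta^2$. Then $\zeta^2$ is additive along increasing sequences of models, and*

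$$
0\le\zeta^2\le\sum_p\theta_pW_p(a'),\qquad|r_{a'}-r_a|\le2\zeta,\tag{4}
$$

$$
D_L(a')\le D_L(a)-\frac{\beta^2}2\sum_p\theta_pW_{p,L}(a)+5\beta^2\zeta.\tag{5}
$$

*Proof.* Add to $\beta H$ an independent field $uH'$ whose terms have variances $\theta_\alpha$, and let $F(u)=\mathbb E\log Z$. Gaussian integration by parts gives $F'=u\sum\theta_\alpha(1-W_\alpha)$. Also $F''=\frac12\mathbb E\langle[H'(\sigma^1)-H'(\sigma^2)]^2\rangle$. Given the two replicas, this difference has mean zero, because a relabeling exchanges them. Bounding its variance by (2) gives $F''\le F'/u$. Hence $\partial_\beta e\le A$, and $\sum\theta_\alpha W_\alpha$ is nondecreasing in $u$. Since $\zeta^2=\int_0^1\sum_p\theta_pW_p(a+u\theta)\,du$, the first part of (4) follows.

The two relative entropies between $Q_\beta$ and $Q_{\beta'}$ add up to $V\bar c\,(\beta'-\beta)^2$. By (2), there is a coupling with $\mathbb E|g'-g|^2$ at most this quantity. Now $S(\Pi_L^c)$ is a convex function of $\beta g$. Bound it below by its tangent at $\beta g$, and write
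$$\beta'g'-\beta g=\beta'(g'-g)+(\beta'-\beta)g.$$
The gradient has components $\sqrt{a_\alpha}\,[\langle\phi_\alpha\rangle-\phi_\alpha(0)]$, with the average taken in the cavities. Its product with $g$ has mean zero, since the old and new configurations are exchangeable. Its mean square norm is at most $V(1-\Theta_L+\delta)$. The Cauchy-Schwarz inequality gives (3).

For (b), treat the added terms as independent of the old ones. Let $\tilde Q$ be the product of $Q_a$ with unit Gaussians of mean $\beta\sqrt{\theta_\alpha}\,\phi_\alpha(0)$ for the added couplings. Then
$$\log(dQ_{a'}/d\tilde Q)=\log Z_a-\log Z_{a'}+V\beta^2|\theta|/2,$$
so (2) gives $\mathcal W(Q_{a'},\tilde Q)\le\beta\zeta\sqrt V$. Applying this to the linear function $H(0)$ yields $|e_{a'}-e_a-\beta|\theta||\le\sqrt2\,\beta\zeta$. This proves the rest of (4), and also
$$s(a')\le s(a)-\beta^2|\theta|/2+2\beta^2\zeta.$$

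Under $\tilde Q$, the added couplings are a noisy observation of the reference configuration. The mean of $S(\Pi_L^c)$ is therefore $Vs_L(a)$ minus the information this observation carries, given the walls. By the Gaussian channel bound, the information is at most $\frac12V\beta^2\sum\theta_p(1-W_{p,L})$. Finally, $S$ is $3\beta\sqrt V$-Lipschitz, so passing to $Q_{a'}$ changes its mean by at most $3V\beta^2\zeta$. This gives (5). ∎

The same estimates show that adding any terms of total variance $|\theta|\le1$ per site changes $f$, $\beta e$, $s$ and $s_L$ by $O(\lambda\sqrt{|\theta|})$. Applied to the terms joining large disjoint boxes, this proves that the limits $N\to\infty$ exist. It also shows that $D_L$ is continuous in $a$, uniformly in $L$. By (3) and $ds=-\beta\,de$, the function $D_L/\lambda$ is 6-Lipschitz in $b$.

Next we show that an interface between agreement and disagreement has a surface cost on all scales. Let $\partial X$ be the set of bonds leaving $X$. Let $\mathcal I_X$ be the event that, on every such bond, $\sigma$ is zero at the end in $X$ and nonzero at the other end. Given $K$, let $\mathcal X_n$ consist of the sets with $|\partial X|=n$ for which the origin and all ends of $\partial X$ lie in a connected set of at most $Kn$ sites.

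**Lemma 2.** *Let $\tau=1/(25d)$. For every $K$ there is $c>0$ such that, for large $p_0$, $q$ and $N$, uniformly in $a$, $b$ and $n\ge1$, one has $|\mathcal X_n|\le q^{\tau n/4}$ and*

$$
Q\big(\mu(\mathcal I_X)>q^{-\tau n}\text{ for some }X\in\mathcal X_n\big)\le q^{-cn^{1/4}}.\tag{6}
$$

*Proof.* Constants in this proof may depend on $K$. We first construct an additive substitute for $S$. Choose $z,z'$ independently and uniformly in $\Lambda$, and translate the system of dyadic cubes by $z$. With $\chi=1/(100d)$ and an integer $\kappa$ to be fixed, put

$$L_k=2^{\kappa+\lceil(1+2\chi)k\rceil},\qquad w_k=2^{\lceil\chi k\rceil},\qquad k\ge0.$$

Let $\mathcal P_k$ be the array of slabs of width $w_k$ and period $L_k$, in all $d$ directions, translated by $z'$. It is empty if $L_k>N$. The *rank* of $x$ is the largest $k$ with $x\in\mathcal P_k$, or $-1$ if there is none. Order the sites by decreasing rank. Within each rank, order them so that the sites of every dyadic cube are consecutive. Define

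$$v(X)=-\sum_{x\in X}\log\mu(\sigma_x=0\mid\sigma_y=0\text{ for all }y\prec x),$$

and let $\bar v$ be its average over $z,z'$. The chain rule gives $v(\Lambda)=\log Z-\beta H(0)$, and translation invariance gives $\mathbb E_Q\bar v(X)=s|X|$. Undoing the relabeling and summing the conditional probabilities over the reference configuration gives

$$
\mathbb E_Qe^{S(X)-v(X)}=1,\qquad\mathbb E_Qe^{v(X)}=q^{|X|}.\tag{7}
$$

*The weight of an interface.* Let $H_X$ be the sum of the terms inside $X$, and let $F_X=\mathbb E\log\sum_{\sigma_X}e^{\beta H_X}$. Let $\mathcal N$ be the sum of $\|H_\alpha\|_\infty$ over cubes meeting both $X$ and $X^c$. Let $\xi$ denote the entries $g_{xy}(0,j)$ with $j\ne0$, for the boundary bonds with $x\in X$. Let $\Phi$ be the log partition function of $X^c$ in the boundary fields $\xi/\sqrt d$, with its boundary spins nonzero. Factorizing across $\partial X$ gives

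$$\log\mu(\mathcal I_X)\le\beta H_X(0)+S(X)+\Phi-\log Z+3\beta\mathcal N.$$

Write $\bar\Phi$ for the average of $\Phi$ over standard Gaussian $\xi$. As in Ref. [12], let $G(Y)$ be the $P$-expectation of $\log Z$ given the terms inside $Y$. Apply Jensen's inequality to $\log Z$, first with $\sigma_X$ drawn from the Gibbs measure of $H_X$, and then in the crossing cube terms. This gives $G(X^c)\ge F_X+\bar\Phi$. Therefore

$$
\log\mu(\mathcal I_X)\le\Psi(X)-F_X+[S(X)-\bar v(X)]+[\Phi-\bar\Phi]+3\beta\mathcal N,\tag{8}
$$
$$\Psi(X):=\beta H_X(0)+\bar v(X)+G(X^c)-\log Z.$$

Each of the last three terms in (8) exceeds $\tau\lambda n/4$ with probability at most $q^{-cn}$, for the following reasons.

- For the first, use (7) and Jensen's inequality.
- For the second, condition on all couplings except $\xi$. The density of $\xi$ relative to the Gaussian is proportional to $1/Z$, which is decreasing, whereas $\Phi$ is increasing. By Harris' inequality [13], the upper tail of $\Phi$ is at most its tail for Gaussian $\xi$. Now use (2), with $\mathrm{Lip}(\Phi)^2\le\beta^2n/d$.
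- For the third, at most $np^{4d}$ cubes of side $p^4$ cross $\partial X$, and each has $\beta\,\mathbb E\|H_\alpha\|_\infty\le C\lambda2^{-p/2}p^{2d}$. Thus $\beta\mathcal N$ has mean $o(\lambda n)$ as $p_0\to\infty$, and squared Lipschitz constant at most $C\lambda n$.

We show below that $|\mathcal X_n|\le e^{Cn}$. For large $q$, these three bounds therefore hold simultaneously on $\mathcal X_n$.

*The mean.* Let $\bar g=\mathbb E_Qg_{xy}(0,0)$. Choose spins in lexicographic order, each maximizing its bonds to earlier neighbors. Almost every choice is a maximum of $q$ independent standard Gaussians, so $f\ge0.98\beta\beta_0$. Convexity gives $e\ge(f-\lambda)/\beta\ge0.42\beta_0$. The cubes contribute at most $\delta\beta$ to $e$. Hence $\sqrt d\,\bar g\ge0.4\beta_0$, that is, $\bar g^2/4\ge2\tau\lambda$.

For a family of terms $\mathcal T$, let $\psi(\mathcal T)$ be the relative entropy of its marginal under $Q$ with respect to $P$. This is the mutual information between those couplings and $\sigma$. It equals $V(\lambda-s)$ for the family of all terms, and is at least $\bar g^2/2$ for a single bond. Since $P$ is a product measure, Shearer's inequality [13] gives
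$$\sum_i\psi(\mathcal T_i)\le m\,\psi(\text{all terms})$$
whenever each term belongs to at most $m$ of the families. For the same reason, $\psi$ is superadditive on disjoint families.

Let $\mathcal T$ consist of the terms inside $X$, together with the $n/2$ bonds leaving $X$ in a positive direction. Its $V$ translates cover each term at most $|X|$ times. Thus

$$\psi(\text{terms inside }X)+n\bar g^2/4\le\psi(\mathcal T)\le|X|(\lambda-s).$$

In the Gibbs variational principle for $F_X$, use the conditional law of $\sigma_X$ given the terms inside $X$. Its entropy is at least $|X|\lambda-\psi(\text{terms inside }X)$. We obtain

$$F_X\ge\beta\,\mathbb E_QH_X(0)+s|X|+n\bar g^2/4\ge\mathbb E_Q\Psi(X)+2\tau\lambda n.$$

It remains to prove that $\hat\Psi:=\Psi-\mathbb E_Q\Psi$ is at most $\tau\lambda n/4$ throughout $\mathcal X_n$.

*The fluctuations.* Fix $z,z'$, and use $v$ in place of $\bar v$ for now. We follow the coarse-graining of Refs. [14]. Let $X_k$ be the union of the dyadic cubes of side $\ell=2^k$ that are at least half filled by $X$. By the isoperimetric inequality in a box, $|X_k\triangle X_{k+1}|\le Cn\ell$, and the boundary of $X_k$ has at most $Cn\ell^{1-d}$ faces of side $\ell$.

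Each face lies within distance $2\ell$ of the connected set in the definition of $\mathcal X_n$. A tour of that set lists the faces by displacements of total length at most $Cn$. Hence the pair $(X_k,X_{k+1})$ takes at most $\exp[C(k+1)n\ell^{1-d}]$ values. For $k=0$ this bounds $|\mathcal X_n|$. Once $\ell^{d-1}>Cn$ or $\ell=N$, the set $X_k$ is $\emptyset$ or $\Lambda$, and $\hat\Psi$ vanishes on both. So $\hat\Psi(X)$ is a sum of increments $\hat\Psi(X_k)-\hat\Psi(X_{k+1})$ with $\ell\le C\sqrt n$.

By (2), the increments of $\beta H_X(0)$ and of $G$ are sub-Gaussian with variance parameter $C\lambda n\ell$. For $G$, subtract from both values the conditional expectation given the terms they share.

To treat $v$, let $Y$ be $X_k\setminus X_{k+1}$ or $X_{k+1}\setminus X_k$, and let $Y'$ be its subset of rank at least $k$. By (7), the nonnegative variable $v(Y')$ has mean at most $\lambda|Y'|$. It exceeds $\lambda|Y'|+u$ with probability at most $e^{-u}$.

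The rest of $Y$ splits into runs $R$ of consecutive sites, one for each $\ell$-cube of $Y$ and each of the $k+1$ lower ranks. The quantity $v(R)$ is minus the log probability that $\sigma_R=0$ when all earlier sites are frozen. These include $\mathcal P_k$, which cuts the torus into cells of side at most $L_k$. Delete the cube terms of side larger than $w_k$ that meet a cell touching $R$, and let $\mathcal N_R$ be the sum of their sup norms. This replaces $v(R)$ by a variable $v'(R)$ with
$$|v(R)-v'(R)|\le2\beta\mathcal N_R.$$
The new variable depends only on terms within distance $CL_k$ of $R$, and has squared Lipschitz constant at most $C\lambda L_k^d$.

Each coupling enters at most $C(k+1)(L_k/\ell)^d$ of the $v'(R)$. A cube of side $p^4$ enters at most $p^{4d}$ times that many of the $\mathcal N_R$. Thus $\sum v'(R)$ and $\beta\sum\mathcal N_R$ both have squared Lipschitz constant at most

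$$C\lambda|Y|(k+1)^2(L_k/\ell)^{3d}\le C_\kappa\lambda n\ell^{1.1}.$$

The mean of $\beta\sum\mathcal N_R$ is at most

$$C\lambda n\ell(k+1)(L_k/\ell)^d\sum_{p\ge p_0,\ p^4>w_k}2^{-p/2}p^{6d}.$$

Summed over $k$, this is $o(\lambda n)$ as $p_0\to\infty$.

Fix $\gamma_0>0$, and for $\gamma\ge\gamma_0$ put $u_k=\gamma\lambda[(k+1)n\ell^{1-d}+n^{1/4}]$. For large $q$, the number of pairs $(X_k,X_{k+1})$ is at most $e^{u_k/2}$. Since $d\ge3$,

$$\sum_k\sqrt{\lambda n\ell^{1.1}u_k}\le\sqrt\gamma\,\lambda n\sum_k\Big(\sqrt{k+1}\,\ell^{(2.1-d)/2}+\ell^{0.55}n^{-3/8}\Big)\le C\sqrt\gamma\,\lambda n.$$

A union bound now shows that, outside probability $Cn\,q^{-\gamma n^{1/4}/2}$, every $X\in\mathcal X_n$ satisfies

$$\hat\Psi(X)-\lambda h(X)\le[C_\kappa(\sqrt\gamma+\gamma)+o(1)]\lambda n.$$

Here $h(X)$ counts the sites of rank at least $k$ in $X_k\triangle X_{k+1}$, summed over $k$. The sets $X_k$ do not depend on $z'$, and a site has rank at least $k$ with probability at most $C2^{-\kappa}\ell^{-1-\chi}$. So $h(X)$ has $z'$-average at most $C2^{-\kappa}n$.

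Choose $\kappa$ to make this average at most $\tau n/12$. Then choose $\gamma_0$ small and $p_0$ large. Integrating the tail bound over $\gamma$ gives

$$\mathbb E_Q\Big(\max_{X\in\mathcal X_n}[\hat\Psi(X)-\lambda h(X)]-\tau\lambda n/12\Big)_+\le q^{-cn^{1/4}}.$$

Averaging over $z,z'$ and applying Markov's inequality proves the required bound for $\bar v$. ∎

We can now distinguish the two phases. Define

$$\eta_L=\frac{D_L}{\lambda\pi_L},\qquad\Sigma=\sup_L\big(D_L/\lambda-2\delta\pi_L\big)_+.$$

The function $\Sigma$ is continuous in $a$ and 6-Lipschitz in $b$. We call the system *liquid* if $\Sigma>0$, and *glass* if $\Sigma=0$. In a glass, $\eta_L\le2\delta$ for every $L$.

**Lemma 3.** *One always has $1-\Theta_L\le C(\delta+\eta_L)$. In a liquid, $W_0\le q^{-c}$ and $W_p\le2\delta^p$.*

*Proof.* Draw the dual plaquettes separating $\{\sigma_x=0\}$ from its complement, and call their connected components contours. A contour is *large* if its diameter is at least $N/4$. Any other contour with $n$ plaquettes encloses at most $n^{d/(d-1)}$ sites. By Lemma 2, $\mathcal I_X$ occurs for some $X\in\mathcal X_n$ with probability at most $q^{-cn^{1/4}}$, after decreasing $c$.

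If there are large contours, flip the interiors of all the others. This produces a set $X$ for which $\mathcal I_X$ holds, with $n\ge N/4$ and at most $4n/N$ boundary components. It belongs to $\mathcal X_n$ if $K\ge C$. Large contours are thus absent with probability tending to one. The sites enclosed by no contour then form a *sea*, which either agrees or disagrees with the reference configuration. The origin is enclosed with probability at most $q^{-c}$.

Let $B$ be a cube of side $m$ containing the origin, or the whole torus. Sort the outermost contours whose interiors meet $B$ into classes, by size in $[2^i,2^{i+1})$. Call a class *heavy* if it encloses more than $\delta|B|2^{-i-1}$ sites of $B$. The other classes together enclose at most $\delta|B|$ of its sites.

A heavy class with $k$ members satisfies $m\le C\delta^{-1/d}k^{1/d}2^i$, since $(2d-1)/[d(d-1)]\le1$. Any $k+1$ points of $B$ can be joined by paths of total length $Cmk^{1-1/d}$, which is at most $C\delta^{-1/d}k2^i$. Take $K=C\delta^{-1/d}$. The union of the heavy interiors, if nonempty, then lies in $\mathcal X_n$ with $n\ge m/K$. Moreover $\mathcal I_X$ holds for this union or for its complement. Consequently

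$$
\Pr(\text{no large contour, and more than }\delta|B|\text{ sites of }B\text{ enclosed})\le q^{-cm^{1/4}}.\tag{9}
$$

By (2), the quantity $-\log\mu(\sigma_{\Pi_L}=0)=S(\Lambda)-S(\Pi_L^c)$ equals $VD_L+o(V)$ in probability. Freezing the walls therefore multiplies probabilities by at most $e^{VD_L+o(V)}$. By (6), the heavy contours in the frozen system have total size at most $2VD_L/(\tau\lambda)+o(V)$, with probability tending to one. Each lies in a cavity, and so encloses at most $L$ times its size. The fraction of disagreeing sites is thus at most $\delta+2d\eta_L/\tau$. This proves the first claim.

In a liquid, choose $L$ with $\eta_L>2\delta$. Suppose that the sea agrees. By (9) with $B=\Lambda$, the replicas then differ on at most a fraction $\delta$ of one of the $L^d$ translates of $\Pi_L$, up to an event of vanishing probability. There are at most $(2q^\delta)^{|\Pi_L|}$ such wall configurations. But the wall configuration of the second replica typically has probability at most $q^{-2\delta|\Pi_L|}$. So the sea agrees with probability tending to zero.

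It follows that $W_0\le q^{-c}$. By (9) with $m=p^4$, we also have $W_p\le\delta^p+q^{-cp}\le2\delta^p$. ∎

The next lemma says that a glass has a small specific heat, and that a single weak coupling turns a nearly critical liquid into a glass.

**Lemma 4.** *(a) If the system is a glass at $\beta$, then $\bar c(\beta,\beta')\le C\delta$ for $\beta'>\beta$.*

*(b) If $p\ge p_0$, $a_p=0$ and $\Sigma\le7\cdot4^{-p}$, then raising $a_p$ to $2^{-p}$ produces a glass.*

*Proof.* For (a), Lemma 3 gives $1-\Theta_L\le C\delta$ for every $L$. Let $L\to\infty$ in (3). Since $s_L\to s$ and $ds=-\beta\,de$, we get $\beta\bar c\le\beta'\sqrt{C\delta\bar c}$.

For (b), choose $L$ between $\delta4^p/14$ and $\delta4^p/7$. Then $\eta_L\le3\delta$, so $D_L\le42d\lambda4^{-p}$ and $\Theta_L\ge3/4$. Jensen's inequality gives $W_{p,L}\ge(3/4)^p$. If the new model were liquid, (4) and Lemma 3 would give $\zeta^2\le2(\delta/2)^p$. By (5), its configurational entropy would satisfy

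$$D_L/\lambda\le42d\,4^{-p}-0.8\,(3/8)^p+C(\delta/2)^{p/2}<0,$$

which is impossible. ∎

We now choose the variances, one scale at a time. Put $p_j=2^jp_0$ and $\Delta_j=4^{-p_j}$, so that $\Delta_{j+1}=\Delta_j^2$. Take $q$ so large that $q^{-c}\le\Delta_0^6$. By Lemma 3, every liquid has

$$r\le C\Delta_0^6.\tag{10}$$

If a liquid $a'$ is obtained from $a$ by increasing only variances with $p\ge p_j$, then (4) gives

$$
\zeta\le\Delta_j^6,\qquad|r_{a'}-r_a|\le2\Delta_j^6.\tag{11}
$$

Start from the nearest-neighbor model $a=0$. The bound $\partial_\beta e\le1$, the annealed bound on $f$, and $e=\beta(1-W_0)$ give

$$1-b^2\le s/\lambda\le1-b^2+2b^2W_0.$$

Since $D_1=s$, the model has $\Sigma\ge0.19-2\delta$ at $b=0.9$. It cannot be liquid for $b\ge1+\delta$, where $s$ would be negative. So $\Sigma=4\Delta_0$ at some point with $|b-1|\le2\delta$. Let $I_0$ be the interval of length $\Delta_0$ centered there.

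Divide $I_0$ successively into cells of lengths $\Delta_1,\Delta_2,\dots$. To each cell $I$ of generation $j$ we attach a model $a_I$, using only $p_0,\dots,p_{j-1}$, such that

$$\Delta_j\le\Sigma(a_I)\le7\Delta_j\quad\text{on }I.$$

This holds for $I_0$ with $a=0$, by the Lipschitz bound. Given a child $I'$ of $I$, Lemma 4(b) and continuity provide a value $a_{p_j}\le2^{-p_j}$ for which $\Sigma=4\Delta_{j+1}$ at the center of $I'$. The Lipschitz bound then gives the required inequalities on $I'$.

Let $\rho_j$ be the measure on $I_0$ that equals $dr_{a_I}$ on each cell $I$ of generation $j$. Its density lies in $[0,2]$. By (11), every interval $J\subset I_0$ satisfies

$$|\rho_{j+1}(J)-\rho_j(J)|\le4\Delta_j^6\,(|J|/\Delta_{j+1}+2).$$

Hence $\rho_j$ converges to a positive measure $\rho$, and

$$
|\rho(J)-\rho_j(J)|\le C\Delta_j^3|J|\qquad\text{if }|J|\ge\Delta_j^3.\tag{12}
$$

In particular $\rho(I_0)\le C\Delta_0^4$, by (10).

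By the Hardy-Littlewood maximal inequality, the points lying in some interval $J$ with $\rho(J)>\delta|J|$ have total measure at most $2\rho(I_0)/\delta\le\Delta_0/4$. The points lying within $\Delta_j^{3/2}$ of an end of their generation-$j$ cell, for some $j$, have measure at most $2\Delta_0\sum_j\Delta_j^{1/2}\le\Delta_0/4$. Choose $b_K=\beta_K/\beta_0$ outside these two sets. Let $a^{(j)}$ be the models of the cells containing $b_K$, and let $a^*$ be their limit. This is the model of the theorem. By continuity it is a glass at $b_K$.

We claim that $a^*$ is liquid for $b<b_K$, with

$$
\bar c(\beta,\beta_K)\ge1-2\delta,\tag{13}
$$

and that it is a glass for $b>b_K$. Let $J$ be the interval between $b$ and $b_K$.

Suppose first that $\Delta_j^3\le|J|<\Delta_j^{3/2}$ for some $j$. Then $J$ lies in the cell of $a^{(j)}$. Let $a'$ be any model on the segment from $a^{(j)}$ to $a^*$. At $b_K$ all the $a^{(i)}$ are liquid. By additivity and continuity of $\zeta^2$, the bounds (11) therefore hold there between $a^{(j)}$ and $a'$. If they also hold at $b$, then (12) bounds the increment of $r_{a'}$ over $J$ by

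$$\rho_j(J)+4\Delta_j^6\le2\delta|J|.$$

In that case $a'$ satisfies (13).

Let $b<b_K$. The model $a^{(j)}$ is liquid at $b$. If $a^*$ were not, we could take $a'$ to be the first glass on the segment. It is a limit of liquids, so (11), and hence (13), would hold for it. This contradicts Lemma 4(a). Thus $a^*$ is liquid at $b$ and satisfies (13).

Let $b>b_K$. If $a^*$ were liquid at $b$, it would again satisfy (13). This contradicts Lemma 4(a) applied at $b_K$.

The remaining case is $|J|\ge\Delta_0^{3/2}$. The bound (10) holds for $a^*$ at $b_K$ by continuity, and at any $b$ where $a^*$ is liquid. Since $r\ge0$, this gives (13) for $b<b_K$, and also for any liquid point $b>b_K$. Lemma 4(a) concludes as before, and the claim is proved.

We can now read off the critical behavior, with $M=\delta^{-1/2}$. Consider first the liquid, $0<t\le\sqrt\delta$. The Lipschitz bound gives $\eta_L\le2\delta+7Lt$. By Lemma 3,

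$$
1-\Theta_L\le C\sqrt\delta\qquad\text{for }L\le\sqrt\delta/t.\tag{14}
$$

For larger cavities, use $0\le D_L\le d\lambda/L$ to get

$$s_L(\beta)-s_L(\beta_K)\ge\beta\beta_K\bar c\,t-d\lambda/L.$$

Comparing this with (3) and using (13) gives

$$\sqrt{1-\Theta_L+\delta}\ge(1-t)(1-2\delta)-\frac d{Lt}.$$

Thus $\Theta_L\le C\sqrt\delta$ for $L\ge M/t$. This proves statement 1.

For the configurational entropy, take $\sqrt\delta/(2t)<L\le\sqrt\delta/t$ and write

$$D_L(\beta)=[s(\beta)-s(\beta_K)]-[s_L(\beta)-s_L(\beta_K)]+D_L(\beta_K).$$

The first bracket is $[1+O(\sqrt\delta)]\beta_K^2t$, by (13) and $\bar c\le A$. The second is $O(\delta^{1/4})\beta_K^2t$, by (3) applied in both directions, since (14) holds at both temperatures. The last term is at most $2d\delta\lambda/L=O(\sqrt\delta)\beta_K^2t$. This proves statement 2.

At and below $T_K$ the system is a glass, so Lemma 3 gives statement 3. Statement 4 follows from Lemma 1(a), Eq. (13) and Lemma 4(a). Taking $\delta$ small enough completes the proof of the theorem. ∎

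The mechanism is the one proposed in Ref. [3]. The entropy gained by melting a cavity grows as $tL^d$, the cost of its interface grows as $L^{d-1}$, and they balance at $L\sim1/t$. Quenched fluctuations act as a random field, as anticipated in Ref. [6], but Lemma 2 shows that they do not overcome the surface cost when $d\ge3$. For these models $\nu=1$ exactly, which excludes $\nu=2/d$. The specific heat, measured by one-sided difference quotients at $T_K$, falls from nearly $2\log q$ to a small fraction of that value.

The result has limitations. The number of states is fixed but large, and we say nothing about the dynamics or the penetration length of Ref. [3]. More importantly, the variances $a_p$ are constructed rather than arbitrary. Their sum can be made as small as desired by increasing $q$, and the admissible choices of $b_K$ fill at least half of $I_0$. Their role is to keep $T_K$ away from any weak singularities that the liquid might have. Proving the same exponents for $a=0$, at fixed $q$, requires ruling out such singularities at $T_K$ itself, and is not achieved here.

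---

[1] T. R. Kirkpatrick, D. Thirumalai and P. G. Wolynes, Phys. Rev. A **40**, 1045 (1989).

[2] J.-P. Bouchaud and G. Biroli, J. Chem. Phys. **121**, 7347 (2004). For the entropy of cavity walls, see C. Cammarota and G. Biroli, arXiv:1201.2164.

[3] C. Cammarota, G. Biroli, M. Tarzia and G. Tarjus, Phys. Rev. Lett. **106**, 115705 (2011), arXiv:1007.2509.

[4] J. Yeo and M. A. Moore, arXiv:1208.3044; M. C. Angelini and G. Biroli, arXiv:1604.03717. The latter studies lattice random energy models like the nearest-neighbor part of Eq. (1).

[5] M. Castellana, A. Decelle, S. Franz, M. Mézard and G. Parisi, Phys. Rev. Lett. **104**, 127206 (2010).

[6] J. D. Stevenson, A. M. Walczak, R. W. Hall and P. G. Wolynes, J. Chem. Phys. **129**, 194505 (2008); G. Biroli, C. Cammarota, G. Tarjus and M. Tarzia, arXiv:1807.06301.

[7] A. Vijay, J. Kim and J. Y. Lee, arXiv:2610.12441.

[8] P. M. Aronow, P. Lopatto, E. Marinari and G. Parisi, arXiv:2612.47098, and references therein.

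[9] S. Franz, G. Parisi and F. Ricci-Tersenghi, arXiv:2612.47081.

[10] D. Bakry, I. Gentil and M. Ledoux, *Analysis and Geometry of Markov Diffusion Operators* (Springer, 2014), Chaps. 5 and 9.

[11] H.-B. Chen, F.-H. Ho and V. Issa, arXiv:2610.18744.

[12] M. Aizenman and J. Wehr, Commun. Math. Phys. **130**, 489 (1990).

[13] S. Boucheron, G. Lugosi and P. Massart, *Concentration Inequalities* (Oxford, 2013); M. Madiman and P. Tetali, IEEE Trans. Inf. Theory **56**, 2699 (2010).

[14] D. S. Fisher, J. Fröhlich and T. Spencer, J. Stat. Phys. **34**, 863 (1984); J. Ding and Z. Zhuang, arXiv:2110.04531.
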